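# Generic Non-Smoothness of Geodesics in the Space of Kähler Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact Kähler manifold of dimension at least two, and fix any smooth Kähler potential. We prove that, for an open dense set of second endpoints, the weak geodesic contains no smooth potential other than its endpoints. For a residual set of second endpoints, every intermediate potential has singular support of positive measure. This answers negatively a question of Chen, Feldman and Hu on the generic validity of Donaldson's smoothness conjecture.

The proof starts from a local regularity theorem with no smallness assumption: near a unique nondegenerate minimum of the difference of the endpoints, the weak geodesic has any prescribed finite regularity. In this region we attach an obstruction to smoothness to unstable closed orbits of the Hamiltonian flow of the initial velocity. Generically, the obstructed orbits accumulate on a set of KAM tori of positive measure.

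## 1. Introduction

Let $(X,\omega)$ be a compact connected Kähler manifold of complex dimension $n$, and let
$$\mathcal H=\{\varphi\in C^\infty(X):\ \omega_\varphi=\omega+i\partial\bar\partial\varphi>0\}.$$
Mabuchi [Ma] introduced a Riemannian metric on $\mathcal H$ whose geodesics satisfy $\ddot u=g_u^{j\bar k}\dot u_j\dot u_{\bar k}$. Put $S=\{\tau=t+is:0\le t\le1\}$, and let $\Omega$ be the pullback of $\omega$ to $X\times S$. Following Semmes [Se] and Donaldson [Do], we regard a path $u_t$ as a function on $X\times S$ independent of $s$. The geodesic from $\varphi_0$ to $\varphi_1$ then solves the homogeneous complex Monge–Ampère equation
$$(\Omega+i\partial\bar\partial u)^{n+1}=0,\qquad \Omega+i\partial\bar\partial u\ge0,\qquad u_0=\varphi_0,\quad u_1=\varphi_1. \tag{1.1}$$

Donaldson conjectured that any two points of $\mathcal H$ are joined by a smooth geodesic. By Chen [Ch] and Chu–Tosatti–Weinkove [CTW], (1.1) has a unique bounded solution, and it is $C^{1,1}$. Lempert–Vivas [LV] and Darvas–Lempert [DL] found counterexamples to the conjecture. Darvas [Da1] found counterexamples on every $X$, and a nonempty open set of them when $X\ne\mathbb P^1$. On a flat torus, Hu [Hu] gave examples with arbitrarily close endpoints. The forms $\omega_{u_t}$ can also degenerate [XY, GS].

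In the positive direction, Chen–Feldman–Hu [CFH] joined sufficiently close potentials by nondegenerate $C^4$ geodesics. For the equation over a disc, Yao [Y] proved local smoothness under a local smallness condition and a barrier condition.

These results leave open what happens for typical endpoints. Chen, Feldman and Hu ask two questions about this [CFH, Section 1]. Does every $\varphi_0\in\mathcal H$ have a neighborhood in which a generic potential is joined to $\varphi_0$ by a smooth geodesic? Are two generic potentials at least joined by a nearly smooth geodesic?

### 1.1. Setup and Main Theorems

We give $\mathcal H$ the $C^\infty$ topology, in which it is a Baire space. The *weak geodesic* $u$ is the solution of (1.1). It is the Perron envelope of the bounded $\Omega$-plurisubharmonic ($\Omega$-psh) functions with boundary values at most $\varphi_0,\varphi_1$. In particular, it is increasing in the endpoints and $1$-Lipschitz in them for the supremum norm. The *singular support* of a function is the complement of the largest open set on which it is $C^\infty$.

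**Theorem 1.** *Let $n\ge2$. There is an open set $\mathcal D\subset\mathcal H\times\mathcal H$ with the following properties.*

1. *For every $\varphi_0\in\mathcal H$, the set $\{\varphi_1:(\varphi_0,\varphi_1)\in\mathcal D\}$ is dense in $\mathcal H$.*
2. *If $(\varphi_0,\varphi_1)\in\mathcal D$, then $u_t\notin C^\infty(X)$ for every $t\in(0,1)$.*

Thus the smooth geodesics issuing from any given potential reach only a nowhere dense subset of $\mathcal H$. The first question has a negative answer for every $X$ of dimension at least two, every Kähler class and every $\varphi_0$. The next theorem rules out any version of the second question that requires smoothness outside a closed null set.

**Theorem 2.** *Let $n\ge2$ and $\varphi_0\in\mathcal H$. For all $\varphi_1$ in a residual subset of $\mathcal H$, the function $\varphi_1-\varphi_0$ has a unique minimum point $p$, and for every $t\in(0,1)$ the singular support of $u_t$ meets every neighborhood of $p$ in a set of positive measure.*

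Neither theorem assumes that the endpoints are close. This is made possible by the following local regularity theorem.

**Theorem 3.** *Let $n\ge1$ and $\varphi_0,\varphi_1\in\mathcal H$. Suppose that $\varphi_1-\varphi_0$ attains its minimum at a single point $p$, with positive definite Hessian. For every integer $l$ there is a neighborhood $U_l$ of $p$ such that $u\in C^l(U_l\times[0,1])$ and $\omega_{u_t}>0$ on $U_l$ for all $t$.*

By Theorem 2, for $n\geq 2$ and generic data, $U_l$ cannot be chosen independently of $l$. Theorems 1 and 2 fail on $\mathbb P^1$; see Section 6.2.

### 1.2. Strategy of the Proof

*Step 1. Local regularity.* After a blow-up at $p$, the endpoints become quadratic forms, and we join them by a quadratic geodesic. A Nash–Moser iteration corrects this model to a local solution. As in [Y], we then identify the local solution with the Perron envelope. The global subsolutions come from Kiselman's minimum principle, used as in [DR], so no barrier condition is needed.

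*Step 2. An obstruction along a closed orbit.* Near $p$, the leaves of the Monge–Ampère foliation are strips bounded by orbits of the Hamiltonian flow of $\dot u_0$. Along a closed orbit with Lyapunov exponent $\lambda>0$, the solution has a Taylor expansion of every order below $\pi/\lambda$. On an unstable leaf, the remainder behaves like $\kappa e^{\pi s}\sin\pi t$ as $s\to-\infty$. If $\pi/\lambda\notin\mathbb Z$ and $\kappa\ne0$, no intermediate potential is smooth. We show that $\kappa$ is continuous in the endpoints and strictly increases under suitable positive perturbations. The obstructions of [LV, Da1, Hu] are located at fixed points of the flow and involve only jets of the endpoints there. The number $\kappa$ also depends on the endpoints away from the orbit.

*Step 3. Construction of closed orbits.* We cannot perturb $\dot u_0$ freely, since it is determined by the endpoints. We show that we can still vary freely its $4$-jet at $p$ and the multipliers of a closed orbit. KAM theory and the Birkhoff–Lewis argument then supply the orbits needed in Step 2.

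Section 2 fixes the notation. Sections 3, 4 and 5 carry out the three steps. Section 6 completes the proofs and gives some applications.

## 2. Notations and the Monge–Ampère Foliation

We write $\|\cdot\|_k$ for the $C^k$ norm in all variables, up to $t=0,1$. A real $C^2$ function $v$ on an open subset of $X\times S$ is *nondegenerate* if $g_v=(g_{j\bar k}+v_{j\bar k})$ is positive definite. For such $v$, put
$$Z_v=\partial_\tau+Z_v^j\partial_j,\qquad Z_v^j=-g_v^{j\bar k}v_{\tau\bar k},$$
$$\mathcal G(v)=v_{\tau\bar\tau}-g_v^{j\bar k}v_{\tau\bar k}v_{j\bar\tau},\qquad L_vf=\partial\bar\partial f(Z_v,\bar Z_v).$$
In the frame $(Z_v,\partial_j)$, the form $\Omega+i\partial\bar\partial v$ is block diagonal with blocks $\mathcal G(v)$ and $g_v$. So $v$ is $\Omega$-psh exactly when $\mathcal G(v)\ge0$, and the geodesic equation is $\mathcal G(v)=0$. Taking a Schur complement in this frame gives
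$$\begin{aligned}\mathcal G(v+f)&=\mathcal G(v)+L_vf-g_{v+f}^{j\bar k}(Z_vf_{\bar k})(\bar Z_vf_j),\\ Z^j_{v+f}&=Z^j_v-g_{v+f}^{j\bar k}Z_vf_{\bar k}.\end{aligned}\tag{2.1}$$

Suppose $v\in C^3$, and write $Z=Z_v=\frac12(T-iY)$ with $T,Y$ real. If $\Phi$ is a local potential of $\Omega+i\partial\bar\partial v$, then $Z\Phi_{\bar k}=0$. Applying $\bar Z$ to this identity gives
$$\bar ZZ^j=-g_v^{j\bar k}\partial_{\bar k}\mathcal G(v).\tag{2.2}$$
We also have
$$L_vf=\tfrac14(T^2+Y^2)f-\operatorname{Re}\big((\bar ZZ^j)f_j\big),\qquad [T,Y]=-4\operatorname{Im}\big((\bar ZZ^j)\partial_j\big).\tag{2.3}$$

Now let $v$ be independent of $s$. Then
$$T\dot v=4\mathcal G(v),\qquad Y=\partial_s+\xi_t,\qquad \iota_{\xi_t}\omega_{v_t}=\tfrac12d\dot v_t .$$
We put $H=\dot v_0$ and $\xi=\xi_0$. Let $\phi_s$ be the flow of $\xi$, and let $t\mapsto(F_t(x),t)$ be the trajectory of $T$ from $(x,0)$. Set
$$z(x,\tau)=F_t(\phi_s x).$$

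If $\mathcal G(v)=0$, then $T$ and $Y$ commute and $z(x,\cdot)$ is holomorphic. Its graph is the *leaf* through $x$ of the Monge–Ampère foliation [BK, Se, Do]. The following facts will be used repeatedly.

- The function $\dot v$ is constant on leaves. Hence leaves in a compact level set of $\dot v$ are defined over all of $S$.
- Along a leaf, $L_v=\partial_\tau\partial_{\bar\tau}$.
- If $v'$ is $\Omega$-psh, then $v'-v$ is subharmonic along the leaves of $v$.

The Green function of $-\Delta$ on $S$ is
$$\mathsf g(\tau,\tau')=\sum_{m\ge1}\frac{1}{m\pi}e^{-m\pi|s-s'|}\sin m\pi t\,\sin m\pi t'.\tag{2.4}$$
Both $\mathsf g$ and the Poisson kernel decay like $e^{-\pi|s-s'|}$. This decay has to be compared with growth bounds of the form
$$\|D\phi_s\|\le C_0e^{\mu|s|},\qquad s\in\mathbb R,\quad\mu>0.\tag{2.5}$$

**Lemma 2.1.** *Let $v$ be nondegenerate and independent of $s$, not necessarily a solution.*

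(a) *Suppose (2.5) holds on a compact invariant set, and let $\mu'>\mu$. Then it holds with exponent $\mu'$, and a uniform constant, along orbit segments of $C^1$-nearby vector fields that stay close enough to this set.*

(b) *Let $V$ be a relatively compact invariant open set on which (2.5) holds and $F_t$ is defined for $0\le t\le1$. Suppose $k\mu<\pi$. Suppose also that $T,Y$ are bounded, with derivatives of order $j$ bounded by $C\theta^{j-1}$ for $1\le j\le k$, where $\theta\ge1$. Define*
$$(\mathsf Ge)(F_tx,t)=4\int_S\mathsf g(t,\tau')\,e(z(x,\tau'),t')\,dt'ds'.$$
*In the coordinates $(x,t)\in V\times[0,1]$, this function solves $(\partial_t^2+\xi^2)\mathsf Ge=-4e$ and vanishes at $t=0,1$. Moreover,*
$$\|\mathsf Ge\|_0\le\|e\|_0,\qquad \|\mathsf Ge\|_k\le C\sum_{j\le k}\theta^{k-j}\|e\|_j .$$

*Proof.* For (a), choose $s_0$ with $\|D\phi_{\pm s_0}\|<e^{\mu's_0}$ on the invariant set. This inequality is stable under perturbation, and we iterate it.

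For (b), the variational equations give $\|D^j\phi_s\|\le C\theta^{j-1}e^{j\mu|s|}$ by induction on $j$, and similar bounds for $F_t^{\pm1}$. Since $k\mu<\pi$, we can take the $x$-derivatives and one $t$-derivative under the integral. The equation gives the remaining $t$-derivatives. ∎

## 3. Local Regularity near a Minimum

### 3.1. The Quadratic Model

In this subsection and the next we work on $\mathbb C^n$ with $\omega=0$, so the unknown is the full potential.

**Lemma 3.1.** *Let $Q_1$ be a positive definite real quadratic form on $\mathbb C^n$. There is a smooth path of quadratic forms $Q_t$ from $0$ to $Q_1$ such that $\dot Q_t>0$ and $\mathcal G(|z|^2+Q_t)=0$.*

*Proof.* On quadratic forms, the geodesic equation is a second order ordinary differential equation. Let $\mathcal O$ be the set of positive definite $\dot Q_0$ for which the solution with $Q_0=0$ exists on $[0,1]$. This set is open and nonempty. Along such a solution $\ddot Q\ge0$, so $\dot Q_t>0$, $Q_t\ge0$ and $(\delta_{jk}+Q_{j\bar k})\ge\mathrm{Id}$. The leaves lie in level sets of $\dot Q$, so they are bounded.

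A variation $w$ of the solution is bounded and harmonic on every leaf. If $w_0=w_1=0$, it vanishes identically. So the map $\dot Q_0\mapsto Q_1$ is a local diffeomorphism from $\mathcal O$ to the cone of positive definite forms.

It remains to show that its image is closed in this cone. Suppose $|\partial Q_1|^2\le CQ_1$, and put $b(t)=-C^{-1}\log(1-(1-e^{-C})t)$. Then $b(0)=0$, $b(1)=1$ and $\ddot b=C\dot b^2$, so $\mathcal G(|z|^2+bQ_1)\ge0$. The maximum principle on leaves gives $bQ_1\le Q_t$. By convexity in $t$,
$$\dot b(0)Q_1\le\dot Q_t\le\dot b(1)Q_1 .$$
When $Q_1$ ranges over a compact subset of the cone, the solutions therefore stay in a compact part of phase space. The image is closed, hence it is the whole cone. ∎

### 3.2. Correction by a Nash–Moser Iteration

Iterations of Nash–Moser type were applied to this equation in [CFH, Y]. We iterate directly on the potential. The operator $\mathsf G$ serves as an approximate inverse in the sense of Zehnder [Ze].

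**Proposition 3.2.** *Let $q^*=|z|^2+Q_t$ be as in Lemma 3.1, and let $l\ge4$ and $R>0$. There are $R'>R$, $K\in\mathbb N$ and $\varepsilon>0$ with the following property. If $q$ is smooth on $\bar B_{R'}\times[0,1]$ and $\|q-q^*\|_K\le\varepsilon$, then there is $v\in C^l$ such that*
$$v=q\ \text{ at }t=0,1,\qquad \mathcal G(v)=0\ \text{ on }\bar B_R\times[0,1],\qquad \|v-q\|_l\le\|\mathcal G(q)\|_0^{1/2}.$$

*Proof.* Choose $c$ and $R'$ so that $\dot Q<c-1$ on $\bar B_R\times[0,1]$ and $\dot Q>c+2$ on $\partial B_{R'}\times[0,1]$. Put $A=4l$, $m=4A$ and $K=m+2$. We may assume $\mathcal G(q)\not\equiv0$. Set
$$\theta_0=\|\mathcal G(q)\|_0^{-1/A},\qquad\theta_{j+1}=\theta_j^{3/2}.$$
Then $\theta_0$ is large when $\varepsilon$ is small.

Extension and convolution give smoothing operators $\mathcal S_\theta$ on $\bar B_{R'}\times[0,1]$ such that, for $0\le a\le b\le K$,
$$\|\mathcal S_\theta f\|_b\le C\theta^{b-a}\|f\|_a,\qquad\|f-\mathcal S_\theta f\|_a\le C\theta^{a-b}\|f\|_b .$$
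We apply them only to functions vanishing at $t=0,1$. We subtract from $\mathcal S_\theta f$ the affine interpolation of its values at $t=0,1$. It then also vanishes there, and the estimates are preserved.

Starting from $q_0=q$, we construct smooth functions $q_j$ such that
$$|\mathcal G(q_j)|\le\theta_j^{-A}\quad\text{on }D_j=\{\dot q_j\le c+2^{-j}\},\tag{3.1}$$
$$\|q_{j+1}-q_j\|_k\le C\theta_{j+1}^k\theta_j^{-A},\qquad k\le K.\tag{3.2}$$
In this proof, $j$ indexes the iteration. Suppose $q_j$ has been constructed, and put $\theta=\theta_j$. Summing (3.2) gives
$$\|q_j-q\|_l\le\theta_0^{-A/2},\qquad\|q_j\|_k\le C\theta^{\max(k-4,0)}\quad(k\le K).\tag{3.3}$$
Let $T,Y,\xi,F_t$ be associated with $q_j$. The field $\xi$ is $C^1$-close to a linear field preserving the positive form $\dot Q_0$. Hence (2.5) holds with $\mu=1/m$.

Let $\chi$ be a cutoff function of $\dot q_j$, equal to $1$ where $\dot q_j\le c+\frac58 2^{-j}$ and to $0$ where $\dot q_j\ge c+\frac68 2^{-j}$. Put
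$$e=\chi\,\mathcal G(q_j),\qquad V=\{\dot q_j(\cdot,0)<c+\tfrac78 2^{-j}\}.$$
Along a trajectory of $T$ in $D_j$, the function $\dot q_j$ changes by at most $4\theta^{-A}<2^{-j}/32$. So the trajectories from $V$ stay in $D_j$ and cover the support of $e$. The function $f=\mathsf Ge$ is compactly supported in their union, and we extend it by zero.

Since $2^j\le\theta$, Lemma 2.1 and (3.3) give
$$\|e\|_0+\|f\|_0\le2\theta^{-A},\qquad\|e\|_m+\|f\|_m\le C\theta^m.$$
By interpolation, $\|e\|_2+\|f\|_2\le C\theta^{3-A}$. Define $q_{j+1}=q_j+\mathcal S_{\theta_{j+1}}f$. Then (3.2) holds.

Every point of $D_{j+1}$ lies on a trajectory of $T$ near which $\chi=1$. In the coordinates given by $F_t$ we have $T=\partial_t$ and $Y=\partial_s+\xi+\eta$, where $\eta|_{t=0}=0$ and $\partial_t\eta=[T,Y]$. By (2.2) and (2.3), $\eta$ and its first spatial derivatives are $O(\|e\|_2)$ along such a trajectory. Using (2.3) again, we obtain
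$$|\mathcal G(q_j)+L_{q_j}f|\le C\|e\|_2\|f\|_2\quad\text{on }D_{j+1}.$$
It now follows from (2.1) that, on $D_{j+1}$,
$$|\mathcal G(q_{j+1})|\le C\theta^{6-2A}+C\theta^m\theta_{j+1}^{2-m}\le C\theta^{6-2A}\le\theta_{j+1}^{-A}.$$
The last inequality holds for large $\theta_0$, because $A\ge16$. This proves (3.1) at the next step. By (3.2) and (3.3), the sequence converges in $C^l$ to the required function. ∎

### 3.3. Comparison with the Global Weak Solution

**Lemma 3.3.** *Let $U\subset X$ be a coordinate ball. Let $v$ be a nondegenerate $C^4$ solution on $\bar U\times[0,1]$ with $v_0=\varphi_0$ and $v_1=\varphi_1$. Suppose that $\dot v_0>c_1$ on $\partial U$ and $\varphi_1-\varphi_0>c_1$ on $X\setminus U$. Then $\{\dot u<c_1\}=\{\dot v<c_1\}$, and $u=v$ on this set.*

*Proof.* Since $v$ is convex in $t$, the set $\{\dot v\le c_1\}$ is compact in $U\times[0,1]$. The maximum principle on its leaves gives $u\le v$ there.

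For $c\le c_1$, put $P_c=\min_{0\le t\le1}(v_t-ct)$. This function is $\omega$-psh on $U$ by Kiselman's minimum principle [Ki]. It equals $\varphi_0$ near $\partial U$, so we may extend it to $X$ by $\varphi_0$. Then $P_c\le\min(\varphi_0,\varphi_1-c)$, and therefore
$$u_t\ge P_c+ct .$$
When $c=\dot v_t(x)$, the right side equals $v_t(x)$. Thus $u=v$ on $\{\dot v\le c_1\}$.

If $x\notin U$ or $\dot v_0(x)\ge c_1$, then $P_{c_1}(x)=\varphi_0(x)$, so $\dot u_t(x)\ge c_1$ for all $t$. For any other $x$, we have $\dot u_t(x)=\dot v_t(x)$ until this value reaches $c_1$. After that time $\dot u_t(x)\ge c_1$ by convexity. ∎

The following uniform statement contains Theorem 3.

**Proposition 3.4.** *Suppose a pair of endpoints satisfies the hypothesis of Theorem 3, and let $l\ge4$. There are a neighborhood $\mathcal N\subset\mathcal H\times\mathcal H$ of this pair, a coordinate ball $U$ and a number $c_0$ such that the following hold uniformly for all pairs in $\mathcal N$.*

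1. *The function $u$ is nondegenerate and bounded in $C^l$ on $\bar U\times[0,1]$.*
2. *The set $\{\dot u\le c_0\}$ lies in a fixed compact subset of $U\times[0,1]$.*
3. *The bound (2.5) holds on $\{H\le c_0\}$ with $\mu=1/l$.*
4. *The function $\varphi_1-\varphi_0$ has a unique minimum point $p$. It is a nondegenerate minimum of $H$, with $H(p)<c_0$ and $F_t(p)=p$.*

*Proof.* Put $f=\varphi_1-\varphi_0$ for the given pair. After adding a constant we may assume $f(p)=0$. Choose coordinates at $p$ in which $\omega_{\varphi_0}=i\partial\bar\partial\rho$ with $\rho=|z|^2+O(|z|^3)$. Let $Q_1$ be the quadratic part of $f$, and let $Q_t$ be given by Lemma 3.1. Fix $a\in(0,1)$ with $2a|z|^2\le\dot Q_t\le a^{-1}|z|^2$, and put $R=2/a$.

As $\delta\to0$, the functions
$$q(z,t)=\delta^{-2}\big[\rho+Q_t+t(f-Q_1)\big](\delta z)$$
converge smoothly to $q^*$ on compact sets. Apply Proposition 3.2 and scale back. We obtain a solution $v$ on $\bar B_{R\delta}\times[0,1]$ with endpoints $\varphi_0,\varphi_1$, whose rescaled full potential tends to $q^*$ in $C^l$.

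For small $\delta$, Lemma 3.3 applies on $B_{R\delta}$ with $c_1=aR^2\delta^2$, and $\{\dot v<c_1\}$ contains $\bar B_\delta\times[0,1]$. Take $U=B_\delta$ and $c_0=a\delta^2/4$. Statements 1–3 and the positivity of the Hessian of $H$ follow from closeness to $q^*$. The inequalities $\varphi_0+tf(p)\le u_t\le\varphi_0+tf$ and convexity show that $\dot u_t$ attains its minimum $f(p)$ at $p$. This gives statement 4.

Now fix $\delta$. If the endpoints change by small $\psi_0,\psi_1$, add the rescaling of $(1-t)\psi_0+t\psi_1$ to $q$. All the conditions used above are open, so the conclusions hold uniformly in a neighborhood. ∎

## 4. Analysis along a Closed Leaf

### 4.1. Expansion along a Leaf

Fix a leaf $z(x,\cdot)$ of $u$, and put $d(y,\tau)=\operatorname{dist}(y,z(x,\tau))$.

**Proposition 4.1.** *Suppose $u$ is $C^4$ and nondegenerate near the closure of the image of this leaf in $X\times[0,1]$, and (2.5) holds on the orbit of $x$. Let $k\ge3$ be an integer, and let $k<r<k+1$ with $r\mu<\pi$. Then on some tube $\{d\le\delta\}\subset X\times S$ there is a smooth nondegenerate function $q$, with all derivatives bounded, such that*
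$$q=u\ \text{ at }t=0,1,\qquad|\mathcal G(q)|\le Cd^{k+1},\qquad|u-q|\le Cd^r.\tag{4.1}$$
*All constants are uniform when the hypotheses hold uniformly and the endpoints are bounded in $C^\infty$.*

*Proof.* *Step 1. The leaf and the $2$-jet of $u$ along it are smooth in $\tau$.* After moving $x$ along its orbit, it suffices to consider $|s|\le1$. In a chart where $\omega=i\partial\bar\partial\rho$, put
$$G(x,\tau)=\big(z(x,\tau),\ \partial_z(\rho+u)(z(x,\tau),\tau)\big)\in\mathbb C^{2n}.$$
This map is $C^2$, and it is holomorphic in $\tau$ because $\bar Z(\rho+u)_j=0$. At $t=0,1$ it takes values in the graphs $\Lambda_0,\Lambda_1$ of $\partial(\rho+\varphi_0)$ and $\partial(\rho+\varphi_1)$. These are smooth and maximally totally real, and so are their tangent bundles in $\mathbb C^{4n}$.

For each tangent vector $h$, the map $(G,D_xG\,h)$ is thus a $C^1$ holomorphic curve with boundary on $T\Lambda_0$ and $T\Lambda_1$. Such a curve is smooth up to the boundary, and its derivatives are controlled by its $C^1$ bound [MS, Appendix B.4]. Since $M(\tau)=D_xz(x,\tau)$ is invertible, this proves the claim for the first and second spatial derivatives of $u$. For the value of $u$, use $\dot u=H(x)$ on the leaf.

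*Step 2. The formal solution.* Write points of the tube as $(\exp_{z(x,\tau)}\zeta,\tau)$. Let $\mathcal I^m$ denote the smooth functions that have all derivatives bounded and are $O(d^m)$.

Start with the second order Taylor polynomial of $u$ in $\zeta$. Its errors at $t=0,1$ are smooth and $O(d^3)$. Interpolating them linearly in $t$, using parallel transport, we obtain a smooth $q$ with the correct boundary values and $f=u-q=O(d^3)$.

By (2.1), $Z_q=Z_u$ on the leaf. Differentiation by a field tangent to the leaf preserves the order of vanishing along it. So $Z_qf_{\bar k}=O(d^2)$, and then $Z_q-Z_u=O(d^2)$. For the same reason, $(T_q^2+Y_q^2)f$ has vanishing $2$-jet on the leaf. Also $\bar Z_qZ_q^j=0$ there, because the leaf is holomorphic. Now (2.1) and (2.3) give $\mathcal G(q)=o(d^2)$, that is, $\mathcal G(q)\in\mathcal I^3$. By (2.2), $\bar Z_qZ^j_q=O(d^2)$.

Let $L^0$ be the operator $\partial_\tau\partial_{\bar\tau}$ in the coordinates $(h,\tau)$ defined by $\zeta=M(\tau)h$. It is built from the linearization of $Z_u$ along the leaf. We have shown that, if $W$ is homogeneous of degree $m\geq 3$ in $\zeta$ with the corresponding bounds on two derivatives, then
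$$L_qW=L^0W+O(d^{m+1}),\qquad Z_qW_{\bar k}=O(d^{m-1}).\tag{4.2}$$
These conclusions remain true after adding to $q$ an element of $\mathcal I^3$.

Suppose $\mathcal G(q)\in\mathcal I^m$ with $3\le m\le k$, and let $E$ be its homogeneous part of degree $m$. Define
$$P(M(\tau)h,\tau)=4\int_S\mathsf g(\tau,\tau')\,E(M(\tau')h,\tau')\,dt'ds'.$$
We have $\|M(\tau')M(\tau)^{-1}\|\le Ce^{\mu|s-s'|}$ and $m\mu<\pi$. So $P$ is a polynomial in $\zeta$ with bounded coefficients. It vanishes at $t=0,1$ and solves $L^0P=-E$. Schauder estimates on unit pieces of $S$ give $P\in\mathcal I^m$. Since $2m-2\ge m+1$, (2.1) and (4.2) imply $\mathcal G(q+P)\in\mathcal I^{m+1}$. By induction we reach $\mathcal G(q)\in\mathcal I^{k+1}$, still with $|u-q|\le Cd^3$.

*Step 3. The barrier.* Choose $r\mu<b<a<\pi$, and define
$$W(M(\tau)h,\tau)=\cos\big(a(t-\tfrac12)\big)\int_{\mathbb R}e^{-b|s-\sigma|}\,|M(i\sigma)h|^r\,d\sigma .$$
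This function is $C^2$, homogeneous of degree $r$, and comparable to $d^r$. Differentiating under the integral gives the bounds needed for (4.2), as well as $4L^0W\le-(a^2-b^2)W$.

On the tube $\{d\le\delta\}$, put $q^\pm=q\pm AW$ with $A=C_1\delta^{3-r}$. For a fixed large $C_1$ we have $q^-\le u\le q^+$ on the boundary of the tube. In the tube, $Ad^{r-2}\le C_1\delta$ and $d^{k+1}\le\delta Ad^r$. Hence, for small $\delta$, the functions $q^\pm$ are nondegenerate, and (2.1) and (4.2) give
$$\mathcal G(q^+)\le0\le\mathcal G(q^-).$$

The function $\Theta=\cosh s\,\cos(2t-1)$ is positive, strictly superharmonic, and tends to infinity with $|s|$. If $q^--u-\varepsilon\Theta$ were positive somewhere, it would have an interior maximum. At that point $\mathcal G(q^-)\le\mathcal G(u)+\varepsilon\Theta_{\tau\bar\tau}<0$, a contradiction. Letting $\varepsilon\to0$ gives $q^-\le u$. The same argument gives $u\le q^+$. ∎

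### 4.2. The Obstruction to Smoothness

For the rest of Section 4 and in Section 5, the endpoints lie in a neighborhood $\mathcal N$ from Proposition 3.4. We take $l\ge20$ larger than the integer $l_0$ of Theorem 5.4, and put $V=\{H<c_0\}$. By interpolation, $u\in C^{l-1}(\bar U\times[0,1])$ depends continuously on the pair in $\mathcal N$.

Let $\gamma\subset V$ be a nonconstant closed orbit of $\xi$ with minimal period $s_\gamma$, and let $x\in\gamma$. The map $D\phi_{s_\gamma}(x)$ induces a symplectic automorphism $\Pi$ of
$$\mathcal E=\ker dH(x)/\mathbb R\xi(x).$$
The eigenvalues of $\Pi$ are the *multipliers* of $\gamma$. Write its spectral radius as $e^{\lambda s_\gamma}$. We call $\gamma$ *admissible* if $1$ is not a multiplier, $\lambda>0$ and $\pi/\lambda\notin\mathbb Z$.

Let $\gamma$ be admissible, and put $k=\lfloor\pi/\lambda\rfloor$. Since $\lambda\le1/l$, we have $k\ge5$. Choose $\lambda'<\lambda<\mu$ and $r$ such that
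$$k<r<\pi/\mu,\qquad\pi<\beta:=(k+1)\lambda'<2\pi,$$
and no multiplier has modulus $e^{\lambda's_\gamma}$. Let $q$ be given by Proposition 4.1 for the leaf through $x$. Two choices of $q$ differ by a smooth function that is $O(d^r)$, hence $O(d^{k+1})$.

Consider the strong unstable manifold
$$\mathcal W=\{y:\operatorname{dist}(\phi_sy,\phi_sx)=O(e^{\lambda's})\text{ as }s\to-\infty\}.$$
It has positive dimension. Near $x$ it varies continuously, with uniform constants, under $C^1$-small perturbations of $\phi_{s_\gamma}$ and of its fixed point [HPS, Section 5].

**Lemma 4.2.** *For every $y\in\mathcal W$ there is a number $\kappa(y)$, independent of the choice of $q$, such that*
$$(u-q)(z(y,\tau),\tau)=\kappa(y)\,e^{\pi s}\sin\pi t+O(e^{\beta s})\qquad(s\to-\infty).\tag{4.3}$$
*The error term is uniform along convergent sequences of pairs in $\mathcal N$, with the corresponding orbits and points of their local strong unstable manifolds.*

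*Proof.* The function $u-q$ is bounded in $C^5$ and is $O(d^r)$. Interpolation on balls of radius $d^{r/5}$ gives
$$|\nabla(u-q)|\le Cd^{4r/5},\qquad|\nabla^2(u-q)|\le Cd^{3r/5}.\tag{4.4}$$
Apply (2.1) with $v=u$ and $f=q-u$. Since $6r/5>k+1$, we get $|L_u(u-q)|\le Cd^{k+1}$.

On the leaf through $y$ we have $d\le Ce^{\lambda's}$. The left side $w$ of (4.3) is therefore defined and bounded on a half-strip. It vanishes at $t=0,1$ and satisfies $|\Delta w|\le Ce^{\beta s}$. Cut $w$ off near the end of the half-strip and represent it by the Green function (2.4). The terms with $m\ge2$ contribute $O(e^{\beta s})$, because $\beta<2\pi$. For the term $m=1$, let $E(s')=O(e^{\beta s'})$ vanish for large $s'$. Since $\beta>\pi$,
$$\int e^{-\pi|s-s'|}E(s')\,ds'=e^{\pi s}\int e^{-\pi s'}E(s')\,ds'+O(e^{\beta s}).$$
This proves (4.3) with uniform constants. Changing $q$ changes $w$ by $O(e^{\beta s})$. ∎

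We call an admissible orbit *obstructed* if $\kappa\not\equiv0$ on $\mathcal W$, for some choice of $x$ and of the parameters above.

**Proposition 4.3.** *Let $\gamma\subset V$ be an admissible orbit.*

(a) *If $\gamma$ is obstructed, then $F_t(\gamma)$ lies in the singular support of $u_t$ for every $t\in(0,1)$.*

(b) *If $\gamma$ is obstructed, it continues to an obstructed orbit for all nearby pairs of endpoints.*

(c) *There are arbitrarily small $\psi\in C^\infty(X)$ such that $\gamma$ is an obstructed orbit for the pair $(\varphi_0,\varphi_1+\psi)$.*

*Proof.* (a) Suppose $u_t$ is smooth near $F_t(\phi_{s_0}x)$. For $s=s_0-js_\gamma$, the functions $u_t-q(\cdot,t+is)$ are bounded in $C^{k+1}$ near this point, uniformly in $j\in\mathbb N$. They are $O(d^r)$ with $r>k$, so they are $O(d^{k+1})$. The left side of (4.3) is thus $O(e^{\beta s})$ along this sequence. Hence $\kappa(y)\sin\pi t=0$ for every $y\in\mathcal W$, a contradiction.

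(b) Since $1$ is not a multiplier, $\gamma$ persists on its energy level by the implicit function theorem. It remains admissible, with the same $k,r,\mu,\lambda'$. Take a sequence of pairs converging to the given pair, and points $y_j\to y$ in their strong unstable manifolds, where $\kappa(y)\ne0$. After passing to a subsequence, the corresponding functions from Proposition 4.1 converge locally smoothly to a function satisfying (4.1) for $u$. The left sides of (4.3) then converge for each fixed $\tau$. As the error term is uniform, $\kappa_j(y_j)\to\kappa(y)\ne0$.

(c) We may assume $\kappa\equiv0$. Choose $y\in\mathcal W\setminus\{x\}$; then $y\notin\gamma$. Let $\chi\ge0$ be smooth, positive at $F_1(y)$, and zero near $F_1(\gamma)$. Let $u'$ be the weak geodesic for $(\varphi_0,\varphi_1+\varepsilon\chi)$. We mark its vector fields, flows and leaves by primes.

The function $u'-u$ is nonnegative and subharmonic along the leaves of $u$. By Lemma 2.1(a), an orbit starting at distance $d$ from $\gamma$ avoids the support of $\chi\circ F_1$ for a time at least $\mu^{-1}\log(1/d)-C$ in both directions. The Poisson formula gives
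$$0\le u'-u\le Cd^{\pi/\mu}\le Cd^r .$$
As in (4.4), it follows that $|Z_{u'}-Z_u|\le Cd^{3r/5}$, uniformly for small $\varepsilon$. Thus $\gamma$ is an orbit of $\xi'$ with the same leaf and the same multipliers. Also, $q$ satisfies (4.1) for $u'$ on a thinner tube.

Put $\beta_1=3r\lambda'/5$. Then $\beta_1>\pi/2>1/l$ and $|\xi'-\xi|(\phi_\sigma y)\le Ce^{\beta_1\sigma}$ for $\sigma\le0$. Differentiate $\phi'_{s-\sigma}\phi_\sigma y$ in $\sigma$ and use statement 3 of Proposition 3.4. We find that $y'=\lim_{\sigma\to-\infty}\phi'_{-\sigma}\phi_\sigma y$ exists, and
$$\operatorname{dist}(\phi'_sy',\phi_sy)\le C\int_{-\infty}^se^{(s-\sigma)/l}\,|\xi'-\xi|(\phi_\sigma y)\,d\sigma\le Ce^{\beta_1s}\qquad(s\le0).$$
So $y'$ lies in the strong unstable manifold for $u'$. By dominated convergence, $y'\to y$ as $\varepsilon\to0$.

Gronwall's inequality in $t$ now gives $\operatorname{dist}(z'(y',\tau),z(y,\tau))\le Ce^{\beta_1s}$. By (4.4), the values of $u-q$ at these two points differ by $O(e^{7r\lambda's/5})=o(e^{\pi s})$. Since $\kappa(y)=0$,
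$$(u-q)(z'(y',\tau),\tau)=o(e^{\pi s}).$$

On the other hand, $u'-u$ is nonnegative and superharmonic on the leaf $z'(y',\cdot)$ of $u'$. Its boundary value at $\tau=1$ is $\varepsilon\chi(F_1'y')$, which is positive for small $\varepsilon$. By the Poisson formula, it is at least $ce^{\pi s}$ at $\tau=\frac12+is$ for $s\le0$, with $c>0$. Adding the two estimates gives $\kappa'(y')\ge c>0$. ∎

## 5. Construction of Admissible Orbits

### 5.1. Perturbation of the Hamiltonian

Write $u^\psi,H^\psi,\xi^\psi$ for the objects associated with $(\varphi_0,\varphi_1+\psi)$. Let $\mathsf k(s)$ be the $t$-derivative at $t=0$ of the Poisson kernel of the side $\{t=1\}$ of $S$. Then $\mathsf k(s)=O(e^{-\pi|s|})$, and
$$\int\mathsf k(s)e^{i\nu s}\,ds=\frac{\nu}{\sinh\nu}\quad(\nu\in\mathbb R),\qquad\int\mathsf k=1.\tag{5.1}$$

**Lemma 5.1.** *Let $\gamma\subset V$ be a closed orbit or a zero of $\xi$. Let $E$ be a finite-dimensional space of smooth functions, compactly supported in $F_1(V)$, that vanish together with their differentials on $F_1(\gamma)$. For small $\psi\in E$ we have $\xi^\psi=\xi$ and $H^\psi=H$ on $\gamma$. Moreover,*
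$$H^\psi=H+\int\mathsf k(s)\,\psi\circ F_1\circ\phi_s\,ds+o(|\psi|)\quad\text{in }C^4\text{ near }\gamma .$$

*Proof.* Put $\Gamma=\{(F_tx,t):x\in\gamma,\ 0\le t\le1\}$. Let $w$ be the bounded leafwise harmonic function on $\{\dot u<c_0\}$ with $w_0=0$ and $w_1=\psi$. Explicitly, $w=\tilde\psi+\mathsf G(L_u\tilde\psi)$, where $\tilde\psi=t\,\psi\circ F_1\circ F_t^{-1}$. By Lemma 2.1, $\|w\|_{l-4}\le C|\psi|$. The function $w$ is compactly supported in $\{\dot u<c_0\}$, and we extend it by zero.

Choose $\varrho\in C^2$ comparable to $\operatorname{dist}(\cdot,\Gamma)^2$ and equal to $1$ outside a small neighborhood of $\Gamma$. Put $W=\mathsf G\varrho$. Outside a compact subset of $\{\dot u<c_0\}$ it equals $2t(1-t)$, and we extend it by this formula.

Both $w$ and $W$ vanish with their differentials on $\Gamma$, which is a union of leaves. Hence $|Z_uw_{\bar k}|^2\le C|\psi|^2\varrho$ and $|Z_uW_{\bar k}|^2\le C\varrho$. By (2.1),
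$$\mathcal G(u+w-A|\psi|^2W)\ge\big(A-C-CA^2|\psi|^2\big)|\psi|^2\varrho\ge0$$
on $\{\dot u<c_0\}$, for a fixed large $A$ and small $\psi$. Near the complement of this set, we have only added to $u$ a convex function of $t$. So we have a global subsolution. Together with the maximum principle on leaves, it gives
$$u+w-A|\psi|^2W\le u^\psi\le u+w\quad\text{on }\{\dot u<c_0\}.$$

Thus $u^\psi-u$ vanishes with its differential on $\Gamma$, and (2.1) gives $Z_{u^\psi}=Z_u$ there. Moreover, $u^\psi-u-w$ is $O(|\psi|^2)$ in $C^0$ and bounded in $C^{16}$. By interpolation it is $o(|\psi|)$ in $C^5$ near $\Gamma$. Differentiating at $t=0$ completes the proof. ∎

We will use the following consequence of Brouwer's fixed point theorem. Suppose a continuous map between finite-dimensional manifolds is differentiable at one point, with surjective differential. Then it maps every neighborhood of that point onto a neighborhood of its image.

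**Lemma 5.2.** *Let $\gamma\subset V$ be a nonconstant closed orbit with a multiplier in $[1,\infty)$. There are arbitrarily small $\psi\in C^\infty(X)$ such that $\gamma$ is an admissible orbit of $\xi^\psi$.*

*Proof.* For $\psi$ as in Lemma 5.1, $\gamma$ is an orbit of $\xi^\psi$ with the same period and the same space $\mathcal E$. Let $\Pi(\psi)\in\operatorname{Sp}(\mathcal E)$ be its linearized return map.

For a function $h$ vanishing with its differential on $\gamma$, let $b_h(s)$ be the quadratic form on $\mathcal E$ induced by the Hessian of $h\circ\phi_s$ at $x$. Then $b_h(s+s_\gamma)=\Pi^*b_h(s)$. Identify $\mathfrak{sp}(\mathcal E)$ with quadratic forms. By Lemma 5.1 and variation of constants, $\Pi^{-1}\Pi(\psi)$ is differentiable at $\psi=0$. Up to a nonzero constant, its differential is
$$\psi\longmapsto\int_0^{s_\gamma}\!\!\int_{\mathbb R}\mathsf k(\sigma)\,b_{\psi\circ F_1}(s+\sigma)\,d\sigma\,ds .$$

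Modulo the image of $\Pi^*-\mathrm{Id}$, the function $b_{\psi\circ F_1}$ is periodic. By (5.1), the differential is therefore congruent to $\int_0^{s_\gamma}b_{\psi\circ F_1}$. The curve $F_1(\gamma)$ is smooth by Step 1 of Proposition 4.1, so we may prescribe the normal Hessian of $\psi$ along it. Concentrating this Hessian near one point shows that $\int_0^{s_\gamma}b_{\psi\circ F_1}$ can be any quadratic form.

The image of $\Pi^*-\mathrm{Id}$ corresponds to the tangent space of the conjugacy class of $\Pi$. So, for a suitable $E$, the map $(a,\psi)\mapsto a\Pi(\psi)a^{-1}$ on $\operatorname{Sp}(\mathcal E)\times E$ has surjective differential at $(\mathrm{Id},0)$. Every symplectic map close to $\Pi$ is thus conjugate to $\Pi(\psi)$ for some small $\psi$.

Compose $\Pi$ with a symplectic map near the identity that stretches an eigenvector of the given multiplier. The result has spectral radius greater than $1$. A further small change makes the spectrum simple and different from $1$. Finally, scaling the eigenvalues of largest modulus, and their reciprocals, arranges $\pi/\lambda\notin\mathbb Z$. ∎

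We say that $H$ *has twist* if, in some Darboux coordinates $w$ at $p$ with actions $I_j=|w_j|^2/2$,
$$H=H(p)+\alpha\cdot I+\tfrac12\langle\mathsf BI,I\rangle+O(|w|^5),\tag{5.2}$$
where $\alpha_j>0$ and the symmetric form $\mathsf B$ is nondegenerate both on $\mathbb R^n$ and on $\alpha^\perp$. By Birkhoff's normal form theorem, this holds for an open dense set of $4$-jets with positive definite Hessian.

**Lemma 5.3.** *For fixed $\varphi_0$, the Hamiltonian $H$ has twist for all $\varphi_1$ in an open dense subset of $\{\varphi_1:(\varphi_0,\varphi_1)\in\mathcal N\}$.*

*Proof.* The $4$-jet of $H$ at its minimum depends continuously on $\varphi_1$, so only density needs proof. Apply Lemma 5.1 with $\gamma=\{p\}$. The maps $\phi_s^*$ form a one-parameter group on the space of $4$-jets at $p$ without constant and linear terms. Its generator has purely imaginary eigenvalues, because the Hessian of $H$ is definite. By (5.1), the operator $\int\mathsf k(s)\phi_s^*\,ds$ is invertible. Hence every small change of the $4$-jet of $H$ in this space is realized by a small $\psi$. ∎

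### 5.2. Closed Orbits near Invariant Tori

We use the finitely differentiable KAM theorem of Pöschel [Pö], in the form adapted to elliptic equilibria.

**Theorem 5.4.** *There is an integer $l_0=l_0(n)$ with the following property. Let $\mathsf B$ be an invertible symmetric matrix and $\varepsilon>0$. There is $\eta>0$ such that, for every $a\in\mathbb R^n$ and every $R$ with $\|R\|_{l_0}<\eta$, the Hamiltonian*
$$a\cdot I+\tfrac12\langle\mathsf BI,I\rangle+R(\vartheta,I)\quad\text{on }\mathbb T^n\times[1,2]^n$$
*has a family of invariant Lagrangian tori whose union has positive measure. Each torus is the image of an embedding that is $\varepsilon$-close in $C^5$ to some $\vartheta\mapsto(\vartheta,I_0)$. In this parametrization the flow is linear, and its frequencies are rationally independent and $\varepsilon$-close to $a+\mathsf BI_0$.*

Conley and Zehnder [CZ] showed that such tori are limits of closed orbits. We also need information on the multipliers, so we include the Birkhoff–Lewis argument (compare [Mo]).

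**Proposition 5.5.** *Let $n\ge2$, and suppose $H$ has twist. Let $\mathcal K$ be the closure of the union of the nonconstant closed orbits in $V$ that have a multiplier in $[1,\infty)$. Then $\mathcal K$ meets every neighborhood of $p$ in a set of positive measure.*

*Proof.* By (5.2),
$$\delta^{-4}\big(H(\delta w)-H(p)\big)=\delta^{-2}\alpha\cdot I+\tfrac12\langle\mathsf BI,I\rangle+O(\delta)$$
in $C^{l-1}$ on $\{I\in[1,2]^n\}$. For small $\delta$, Theorem 5.4 applies. The scaling does not change multipliers. It suffices to show that each of the resulting tori lies in $\mathcal K$.

Let $\vartheta\mapsto(\Theta(\vartheta),g(\vartheta))$ parametrize such a torus. The map
$$(\vartheta,I)\mapsto\big(\Theta(\vartheta),\ g(\vartheta)+(D\Theta(\vartheta)^{\mathsf T})^{-1}I\big)$$
is symplectic and of class $C^4$. In these coordinates the Hamiltonian is
$$\mathrm{const}+\nu\cdot I+\tfrac12\langle\mathsf B(\vartheta)I,I\rangle+O(|I|^3).$$
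Here $\mathsf B(\vartheta)$ is close to $\mathsf B$, and $\nu/|\nu|$ is close to $\alpha/|\alpha|$.

On the energy level of the torus, solve for $I_n$ and use $\vartheta_n$ as time. Normalize the angles to have period one. We obtain a time-periodic $C^4$ Hamiltonian in $(\vartheta',I')\in\mathbb T^{n-1}\times\mathbb R^{n-1}$ of the form
$$\nu'\cdot I'+\tfrac12\langle\mathsf B'(\vartheta)I',I'\rangle+O(|I'|^3).$$
Up to a constant factor, $\mathsf B'(\vartheta)$ represents the restriction of $\mathsf B(\vartheta)$ to $\nu^\perp$. For small $\varepsilon$ and $\delta$, the twist condition gives an invertible matrix $\mathsf B_0$ with $\|\mathsf B_0^{-1}\mathsf B'(\vartheta)-\mathrm{Id}\|\le\frac14$.

Choose primitive vectors $(P,N)\in\mathbb Z^{n-1}\times\mathbb N$ with $N\to\infty$ and $N\nu'-P\to0$. Put $J=NI'$, and let $(\vartheta',J)\mapsto(\hat\vartheta,\hat J)$ be the time-$N$ map, lifted to the universal cover. With time rescaled to $[0,1]$, we have $\dot J=O(|J|^2)$, and the matrix of the variational equation is
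$$\begin{pmatrix}0&\mathsf B'\\0&0\end{pmatrix}+O(|J|).$$
So $\|\mathsf B_0^{-1}\partial_J\hat\vartheta-\mathrm{Id}\|\le\frac12$ on a ball $|J|\le\varepsilon_0$ independent of $N$. Also $\hat\vartheta(\vartheta',0)=\vartheta'+N\nu'$. For large $N$, the equation $\hat\vartheta=\vartheta'+P$ therefore has a unique solution $J(\vartheta')$ in this ball. This solution is $C^1$, periodic, and $O(|N\nu'-P|)$.

The form $\hat J\,d\hat\vartheta-J\,d\vartheta'$ is exact, since the map is Hamiltonian. Restricting it to the graph of $J(\vartheta')$ shows that $\hat J-J=\nabla\mathcal A$ for a $C^2$ function $\mathcal A$ on $\mathbb T^{n-1}$. Each critical point of $\mathcal A$ gives a closed orbit in the class $(P,N)$. This orbit is not a multiple cover, because the class is primitive. A column operation on the differential of the time-$N$ map gives
$$\det(\mathrm{Id}-\Pi)=(-1)^{n-1}\det(\partial_J\hat\vartheta)\,\det D^2\mathcal A .$$

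The factor $\det(\partial_J\hat\vartheta)$ has constant sign. Since $n\ge2$, the Euler characteristic of $\mathbb T^{n-1}$ is zero. So either $\mathcal A$ has a degenerate critical point, or $\det D^2\mathcal A$ takes both signs at critical points. In either case some orbit has $\det(\mathrm{Id}-\Pi)\le0$, and hence a multiplier in $[1,\infty)$.

As $N\to\infty$, points of these orbits approach the torus. The set $\mathcal K$ is closed and invariant, and the flow on the torus is minimal. So $\mathcal K$ contains the torus. ∎

## 6. Proof of the Main Theorems and Applications

### 6.1. Proof of Theorems 1 and 2

Fix $\varphi_0$. The potentials $\varphi_1$ that satisfy the hypothesis of Theorem 3 form an open dense subset of $\mathcal H$. This subset is covered by countably many open sets
$$\mathcal U=\{\varphi_1:(\varphi_0,\varphi_1)\in\mathcal N\},$$
with $\mathcal N$ as in Section 4.2. It suffices to prove Theorem 2 in each $\mathcal U$.

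Let $O$ run through a countable basis of the topology of $X$. Let $\mathcal U_O$ be the set of $\varphi_1\in\mathcal U$ for which some obstructed orbit in $V$ meets $O$. It is open by Proposition 4.3(b), so its boundary is nowhere dense. By Lemma 5.3, the set
$$\mathcal R=\{\varphi_1\in\mathcal U:H\text{ has twist}\}\setminus\bigcup_O\partial\mathcal U_O$$
is residual in $\mathcal U$.

Let $\varphi_1\in\mathcal R$, and suppose $O$ meets the set $\mathcal K$ of Proposition 5.5. Then $O$ meets a closed orbit with a multiplier in $[1,\infty)$. By Lemma 5.2, an arbitrarily small change of $\varphi_1$ makes this orbit admissible. By Proposition 4.3(c), a further arbitrarily small change makes it obstructed. Thus $\varphi_1\in\overline{\mathcal U_O}$. Since $\varphi_1\notin\partial\mathcal U_O$, we have $\varphi_1\in\mathcal U_O$.

It follows that $\mathcal K$ lies in the closure of the union of the obstructed orbits. Singular supports are closed, so Proposition 4.3(a) gives
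$$F_t(\mathcal K)\subset\operatorname{sing\,supp}u_t\qquad\text{for all }t\in(0,1).$$
Each $F_t$ is a diffeomorphism onto its image and fixes $p$. Theorem 2 now follows from Proposition 5.5.

For Theorem 1, let $\mathcal D$ be the set of pairs that lie in some $\mathcal N$ and have an obstructed orbit in the corresponding set $V$. It is open by Proposition 4.3(b). For each $\varphi_0$, its slice contains all the sets $\mathcal R$ above, so the slice is dense. The second property is Proposition 4.3(a). ∎

### 6.2. Applications and Remarks

**The Mabuchi distance.** The completion of $\mathcal H$ for the Mabuchi distance $d_2$ is a CAT(0) space, and weak geodesics are its metric geodesics [Da2]. Geodesics in a CAT(0) space are unique. Hence, for $(\varphi_0,\varphi_1)\in\mathcal D$,
$$d_2(\varphi_0,\varphi)+d_2(\varphi,\varphi_1)>d_2(\varphi_0,\varphi_1)\qquad\text{for all }\varphi\in\mathcal H\setminus\{\varphi_0,\varphi_1\}.$$
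So an open dense set of pairs has no midpoint in $\mathcal H$, and no shortest path in $\mathcal H$.

**Algebraic endpoints.** Since $\mathcal D$ is open, it meets every dense class of pairs in a dense set. On a polarized manifold, Fubini–Study potentials of projective embeddings are dense in $\mathcal H$ [Zl]. Thus a dense set of pairs of such potentials is joined by geodesics with no smooth intermediate point.

**The dimension assumption.** On $\mathbb P^1$, every $\varphi_0$ is joined by smooth geodesics to a nonempty open set of potentials. To see this, let $\varphi_1-\varphi_0$ be a sufficiently small Morse function with exactly two critical points. By [CFH, Theorem 1.2], $u$ is $C^4$ and nondegenerate. The leaf through a critical point of $H$ is constant, so this point is critical for every $\dot u_t$, hence for $\varphi_1-\varphi_0$. Each level set of $H$ is therefore an extremum or a single closed orbit, and $D\phi_s$ grows at most linearly on it.

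By Lemma 2.1(a) and compactness, (2.5) holds on $\mathbb P^1$ for every $\mu>0$. Proposition 4.1 then gives uniform polynomial approximations of $u$, of every order and at every point. By Campanato's characterization of Hölder spaces, $u$ is smooth.

We do not know whether, for $n\ge2$, the singular support in Theorem 2 generically has nonempty interior.
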